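\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Continuity of the phase transition in the random cluster model with $1<q<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The phase transition of the random cluster model on $\Z^d$ has long been expected to be continuous for all cluster weights $q \in [1,2]$. In general dimension this is known at the two endpoints: for the Ising model since 2015, and for percolation since 2026. We prove it for every $q \in (1,2)$ and every $d \geq 2$.

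The main new tool is a correlation inequality on finite graphs, which says that unwiring a boundary can at worst raise a disconnection probability to the power $(2-q)/q$. We combine it with the gluing inequality of Kozma and Nitzan, extended to random cluster measures by Jiang, Lang and Sun, in a renormalization that takes place strictly below the critical point.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Few questions in probability are as quick to ask as whether a model percolates at its critical point, and few have held out for as long. For the random cluster model the question comes with a twist, since the answer depends on a parameter. The two most famous values of that parameter have now been dealt with, by methods that have almost nothing in common. This article is about the values in between.

\begin{definition}
Let $G=(V,E)$ be a finite graph with edge weights $w_e \geq 0$, and let $q \geq 1$. The \emph{random cluster measure} $\phi_G$ gives a set $\omega \subseteq E$ of \emph{open} edges probability
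\[
\phi_G(\omega) \propto q^{\kappa(\omega)} \prod_{e \in \omega} w_e,
\]
where $\kappa(\omega)$ counts the connected components, or \emph{clusters}, of $(V,\omega)$.
\end{definition}

Give every edge of $\Z^d$, $d \geq 2$, the weight $p/(1-p)$. The measures on large boxes converge to the \emph{free} measure $\phi^0_{p,q}$. If the boundary of each box is first wired into a single vertex, they converge to the \emph{wired} measure $\phi^1_{p,q}$. Let $\theta^0(p,q) \leq \theta^1(p,q)$ be the corresponding probabilities that the origin lies in an infinite cluster. The critical point $p_c = \sup\{p \mid \theta^1(p,q)=0\}$ lies in $(0,1)$, and the phase transition is called \emph{continuous} if $\theta^1(p_c,q)=0$.

\begin{problem}
For which $d$ and $q$ is the phase transition continuous?
\end{problem}

The conjectured answer is that there is a threshold $Q(d) \geq 2$, equal to $2$ in high dimensions, with continuity below it and discontinuity above it; see \cite[Chapters 6 and 7]{grimmett}. On the complete graph the threshold is indeed $2$~\cite{bgj}. In the plane it is $4$~\cite{dst,dghmt}, and in every dimension the transition is discontinuous for large $q$~\cite{lmmrs}. Thus $[1,2]$ should be exactly the range in which continuity holds in all dimensions. Its endpoints are settled.

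\begin{theorem}[{\cite{ads,kn,blanc,gouere}}]
\label{thm:endpoints}
For $q \in \{1,2\}$ and all $d \geq 2$, the phase transition is continuous.
\end{theorem}

For $q=2$, Aizenman, Duminil-Copin and Sidoravicius~\cite{ads} use random currents and the infrared bound, and neither is available for non-integer $q$. For $q=1$, Kozma and Nitzan~\cite{kn} reduced the problem to a gluing inequality on finite graphs. That inequality was proved in 2026 by AI systems of Anthropic and of OpenAI; see the expositions \cite{blanc,gouere}. Jiang, Lang and Sun~\cite{jls} then extended the gluing inequality to all $q \geq 1$. Our main result fills the gap between the endpoints.

\begin{theorem}
\label{thm:main}
Let $d \geq 2$ and $1<q<2$. Then $\theta^1(p_c,q)=0$.
\end{theorem}

Recall that $\theta^1$ is right-continuous in $p$, and that the free and wired measures agree wherever it vanishes~\cite[Chapter 5]{grimmett}. Theorems~\ref{thm:endpoints} and~\ref{thm:main} therefore give the following.

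\begin{corollary}
Let $d \geq 2$ and $1 \leq q \leq 2$. Then $\phi^0_{p_c,q}=\phi^1_{p_c,q}$, and $\theta^1(p,q) \to 0$ as $p \downarrow p_c$.
\end{corollary}

The gluing inequality does not suffice to carry the percolation proof over, because that proof uses independence in two further places. First, it needs connections inside a box to stay likely whatever has been revealed outside the box. We obtain this from a new inequality.

Given a \emph{field} $h \in [0,\infty]^V$, let $\phi_G^h$ be the random cluster measure on $G$ with an extra \emph{ghost} vertex $\gh$, joined to each $x$ by an edge of weight $e^{h_x}-1$. For $T \subseteq V$, let $\phi^T_G$ be the measure with $T$ wired, which corresponds to $h=\infty$ on $T$ and $h=0$ elsewhere. Write $C_o$ for the cluster of $o$, and $h(C)=\sum_{x \in C}h_x$.

\begin{theorem}[Unwiring inequality]
\label{thm:unwire}
Let $1<q<2$ and $\gamma=(2-q)/q$. For every finite weighted graph $G$, vertex $o$ and field $h$,
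\begin{equation}
\label{unwire field}
\phi_G\big[e^{-\gamma h(C_o)}\big] \leq \phi_G^h(o \ncon \gh)^{\gamma}.
\end{equation}
In particular, $\phi_G(o \ncon T) \leq \phi_G^T(o \ncon T)^\gamma$ for every $T \subseteq V$, and so
\begin{equation}
\label{unwire set}
\phi_G(o \con T) \geq \gamma \, \phi_G^T(o \con T).
\end{equation}
\end{theorem}

Its proof resembles an argument in the work of Ayyer, Linusson and Ravichandran on the bunkbed problem~\cite[Theorem 7.4 and Lemma 7.6]{alr}. They prove a nonlinear correlation inequality for forests by expanding it over a graph and its vertex-deleted subgraphs. The cross terms turn out to be products of differences between the two, and a quantitative form of monotonicity controls their sign. We run a similar mechanism as an induction, deleting one vertex at a time, with covariances in the place of their effective resistances.

Second, the percolation proof reveals fully open boxes, called \emph{seeds}, and needs their positions to be independent of the cluster that is about to meet them. We plant independent seeds by increasing $p$. This would normally say nothing about $p_c$ itself, but we show that one can afford to decrease $p$ by a larger amount beforehand.

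After collecting background in Section~\ref{sec:background}, we proceed as follows.
\begin{enumerate}
\item In Section~\ref{sec:corr} we prove Theorem~\ref{thm:unwire}.
\item In Section~\ref{sec:large} we assume that $\theta^1(p_c,q)>0$, and show that at distance $\varepsilon$ below the critical point a seed typically lies in a cluster with far more than $1/\varepsilon$ vertices.
\item In Section~\ref{sec:seeds} we deduce that long clusters meet seeds planted at a density much smaller than $\varepsilon$. This lets us move a connection from box to box at very little cost.
\item In Section~\ref{sec:renorm} we build an infinite cluster below $p_c$, which is a contradiction.
\end{enumerate}

\section{Background}
\label{sec:background}

\subsection{Notation}
From now on $1<q<2$ and $t=1-1/q$. We allow the weights $0$ and $\infty$, which force an edge to be closed and open respectively. The \emph{coupling} of an edge is $J_e=\log(1+w_e)$. Parallel edges may be merged by adding their couplings.

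Distances in $\Z^d$ are measured in the supremum norm. Let $\Lambda_r=[-r,r]^d \cap \Z^d$, and call $\Lambda_r(x)=x+\Lambda_r$ a \emph{cube of radius $r$}. A \emph{box} is a product of integer intervals, regarded as an induced subgraph, and $\partial$ denotes its inner vertex boundary. For a box or an interval $B$, we write $B^{+r}$ (resp.\ $B^{-r}$) for $B$ enlarged (resp.\ shrunk) by $r$ on every side. An \emph{orthant face} of $\Lambda_r$ is an image of $\{r\} \times [0,r]^{d-1}$ under a symmetry of $\Lambda_r$. There are $d2^d$ of them and they cover $\partial \Lambda_r$.

\subsection{Basics of comparison inequalities}
We use the following standard facts~\cite[Chapters 3 and 4]{grimmett}, usually without comment.
\begin{enumerate}
\item The measure $\phi_G$ satisfies the FKG lattice condition, so increasing events are positively correlated. It is stochastically increasing in each weight.
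\item Conditioning an edge to be closed or open amounts to setting its weight to $0$ or $\infty$. Given all other edges, $e$ is open with probability between $w_e/(w_e+q)$ and $w_e/(w_e+1)$.
\item Let $H$ be a subgraph of $G$, and let $T$ contain all vertices of $H$ that meet an edge outside $H$. The restriction of $\phi_G$ to $H$ lies stochastically between $\phi_H$ and $\phi_H^T$, and its density with respect to $\phi_H$ is at most $q^{|T|}$.
\item The measure $\phi^0_{p,q}$ is invariant under lattice symmetries and ergodic. The probability of an increasing local event is the increasing limit of its probabilities in finite boxes, and is therefore left-continuous in $p$.
\end{enumerate}

\subsection{The gluing inequality}
The only recent result that we need is the following. For $q=1$ and $T$ a single vertex, it is Conjecture 1 of \cite{kn}.

\begin{theorem}[{Jiang--Lang--Sun~\cite{jls}}]
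\label{thm:glue}
Let $G$ be a finite graph with weights in $[0,\infty]$, and let $q \geq 1$. For every vertex $o$ and all nonempty sets of vertices $A$ and $T$,
\[
\phi_G(o \con T) \geq \phi_G(o \con A) \, \min_{a \in A} \phi_G(a \con T).
\]
\end{theorem}

\section{Correlation inequalities}
\label{sec:corr}

\subsection{A model with two fields}
Let $V$ be a finite set with finite couplings $J_{xy} \geq 0$, and let $h,k \in [0,\infty)^V$. Add two vertices $\gh$ and $o$, and join each $x \in V$ to $\gh$ with coupling $h_x$ and to $o$ with coupling $k_x$. A cluster containing neither $\gh$ nor $o$ is called \emph{free}, and so are its vertices. Put
\[
Z(h,k)=\sum_{\omega \,:\, o \ncon \gh} q^{\#\{\text{free clusters}\}} \prod_{e \in \omega} w_e ,
\]
so that $Z(h,k)=Z(k,h)$. Choose $\omega$ with probability proportional to its term in this sum. Colour the cluster of $\gh$ red and that of $o$ blue. As in \cite{bgj}, colour each free cluster independently, red with probability $1/q$ and blue otherwise. Call the resulting measure $\PP_{h,k}$, and define
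\[
R_x=\one(x \text{ is red}), \qquad
Y_x=\one(x \con o)+\frac{\one(x \text{ is free and blue})}{q-1}.
\]
Note that $Y_x=(1-R_x)/(q-1)$ when $k=0$.

Fix the set $U \subseteq V$ of red vertices and the configuration $\omega'$ on $(V \setminus U) \cup \{o\}$. Summing over the edges inside $U \cup \{\gh\}$ shows that this pair has weight
\begin{equation}
\label{red weight}
\exp\Big(h(U)+\sum_{\{x,y\} \subseteq U} J_{xy}\Big)\,(q-1)^{\#\{\text{free clusters of }\omega'\}} \prod_{e \in \omega'} w_e .
\end{equation}
Hence $\partial_{h_x}\EE f=\Cov(f,R_x)$ for every function $f$ of $(R,Y)$, and $\partial_{h_x}\log Z=\EE R_x$. Since $\EE R_x=\PP(x \con \gh)+\PP(x \text{ is free})/q$ and $\EE Y_x=\PP(x \con o)+\PP(x \text{ is free})/q$, exchanging the two fields gives
\begin{equation}
\label{symmetry}
\partial_{k_x}\log Z(h,k)=\EE_{k,h}R_x=\EE_{h,k}Y_x .
\end{equation}

We now describe the decomposition that drives the proofs. Fix $u \in V$. Let $\PP^0$ be the law of $(R,Y)$ when $h_u$ is replaced by $0$, and let $\PP^1=\PP^0(\,\cdot \mid R_u=1)$. By \eqref{red weight}, $\PP^1$ is the model on $V \setminus \{u\}$ with fields $h_x+J_{ux}$ and $k_x$, extended by the constants $R_u=1$ and $Y_u=0$. As $e^{h_uR_u}=1+(e^{h_u}-1)R_u$, the law of $(R,Y)$ under $\PP_{h,k}$ is
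\begin{equation}
\label{mixture}
(1-\lambda)\PP^0+\lambda \PP^1, \qquad \text{where} \quad \frac{\lambda}{1-\lambda}=(e^{h_u}-1)\,\EE^0R_u .
\end{equation}
For a function $f$ of $(R,Y)$, put
\begin{equation}
\label{delta}
\Delta f=\EE^1f-\EE^0f=\frac{\Cov^0(R_u,f)}{\EE^0R_u}.
\end{equation}
The covariance in the mixture is then
\begin{equation}
\label{cov mixture}
\Cov(f,f')=(1-\lambda)\Cov^0(f,f')+\lambda\Cov^1(f,f')+\lambda(1-\lambda)\,\Delta f\,\Delta f'.
\end{equation}

We also need covariances when only one field is present. The configuration $\omega$ has the same law under $\PP_{k,0}$ and $\PP_{0,k}$, up to exchanging $o$ and $\gh$, and this law is a random cluster measure. Let $\tau$ be the probability that $x$ and $y$ lie in a common free cluster. Let $\chi$ be the covariance of the events that $x$ is free and that $y$ is free, which is nonnegative by FKG. Conditioning on $\omega$, we find
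\begin{equation}
\label{one field}
\begin{split}
q^2\Cov_{k,0}(R_x,R_y)&=(q-1)\tau+(q-1)^2\chi,\\
q^2\Cov_{0,k}(R_x,R_y)&=(q-1)\tau+\chi,\\
q^2\Cov_{k,0}(R_x,-Y_y)=q^2\Cov_{0,k}(R_x,-Y_y)&=\tau+(q-1)\chi .
\end{split}
\end{equation}
In particular, all of these are nonnegative.

\subsection{Comparing covariances}
For $q=2$, our first lemma is the inequality of Griffiths, Hurst and Sherman~\cite{ghs}.

\begin{lemma}
\label{lem:ghs}
For all $x,y \in V$, $\Cov_{h,0}(R_x,R_y)$ is nonincreasing in each coordinate of $h$.
\end{lemma}

\begin{proof}
The derivative in $h_z$ is the joint third central moment $\kappa_{xyz}$ of $R_x,R_y,R_z$. We show that $\kappa_{xyz} \leq 0$ for all $x,y,z$, not necessarily distinct. We use induction on $|V|$, and for fixed $V$ on the number of nonzero coordinates of $h$. If $h=0$, then $\EE[R_x \mid \omega]=1/q$ for all $x$, and so
\[
\kappa_{xyz}=\frac{(q-1)(q-2)}{q^3}\,\PP(x \con y \con z) \leq 0.
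\]
Otherwise, apply \eqref{mixture} at a vertex $u$ with $h_u>0$. Write $\Delta_x=\Delta R_x$, which is nonnegative by \eqref{delta} and \eqref{one field}, and $\Gamma_{xy}=\Cov^0(R_x,R_y)-\Cov^1(R_x,R_y)$. Expanding the third moment of the mixture gives
\[
\kappa_{xyz}=(1-\lambda)\kappa^0_{xyz}+\lambda\kappa^1_{xyz}
+\lambda(1-\lambda)\Big((1-2\lambda)\Delta_x\Delta_y\Delta_z-\Delta_x\Gamma_{yz}-\Delta_y\Gamma_{xz}-\Delta_z\Gamma_{xy}\Big).
\]
The first two terms are nonpositive by induction. The induction hypothesis also gives
\[
0 \geq \kappa^0_{uxy}=(\EE^0R_u)\,(\Delta_x\Delta_y-\Gamma_{xy}),
\]
so that $\Gamma_{xy} \geq \Delta_x\Delta_y$ for all $x,y$. The large bracket is therefore at most $-(2+2\lambda)\Delta_x\Delta_y\Delta_z \leq 0$.
\end{proof}

Next we show that two competing fields suppress covariances less than two aligned ones.

\begin{lemma}
\label{lem:compare}
For all $h,k$ and all $x,y \in V$, we have
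\begin{equation}
\label{means}
\EE_{h,k}R_x \leq \EE_{h+k,0}R_x,
\end{equation}
and, both for $f=R_y$ and for $f=-Y_y$,
\begin{equation}
\label{covs}
\Cov_{h,k}(R_x,f) \geq \Cov_{h+k,0}(R_x,f) \geq 0.
\end{equation}
\end{lemma}

\begin{proof}
Under $\PP_{h,k}$, the law of $\omega$ is the random cluster measure with $o$ and $\gh$ wired, conditioned on the decreasing event that no open path joins them. Without the conditioning, it is the measure with the single field $h+k$. By FKG,
\[
\EE_{h,k}R_x \leq 1-t\,\PP_{h,k}(x \text{ is free}) \leq 1-t\,\PP_{h+k,0}(x \text{ is free})=\EE_{h+k,0}R_x .
\]
This is \eqref{means}. The second inequality in \eqref{covs} is contained in \eqref{one field}. We prove the first for all $k,x,y$ and both choices of $f$, by the same induction as before. When $h=0$ it follows from \eqref{one field}, because $(q-1)^2 \leq 1$.

Suppose that $h_u>0$, and decompose $\PP_{h,k}$ as in \eqref{mixture}. Let $\QQ^0$ be $\PP_{h+k,0}$ with $h_u$ replaced by $0$, so that the field at $u$ is $k_u$. Let $\QQ^1=\QQ^0(\,\cdot \mid R_u=1)$, and put $\QQ_\alpha=(1-\alpha)\QQ^0+\alpha\QQ^1$. Increasing $\alpha$ is the same as increasing the field at $u$. By \eqref{means} and the formula for $\lambda$, we have $\PP_{h+k,0}=\QQ_{\lambda'}$ for some $\lambda' \geq \lambda$.

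Now compare $\PP_{h,k}$ with $\QQ_\lambda$ term by term in \eqref{cov mixture}. The induction hypothesis applies to the pairs $(\PP^0,\QQ^0)$ and $(\PP^1,\QQ^1)$, which takes care of the first two terms. For the cross term we use \eqref{delta}. The numerators of $\Delta R_x$ and $\Delta f$ are nonnegative for $\QQ^0$, and by induction they are at least as large for $\PP^0$. The denominator is no larger for $\PP^0$, by \eqref{means}. Hence
\[
\Cov_{h,k}(R_x,f) \geq \Cov_{\QQ_\lambda}(R_x,f) \geq \Cov_{\QQ_{\lambda'}}(R_x,f).
\]
The last step is Lemma~\ref{lem:ghs}, which covers both choices of $f$ since $-Y_y=(R_y-1)/(q-1)$ under every $\QQ_\alpha$.
\end{proof}

The consequence that we need is the following. For $q=2$ it is a case of the inequality of Ding, Song and Sun~\cite{dss}, whose proof is also an induction over vertices.

\begin{corollary}
\label{cor:abc}
Let $a$, $b$ and $c$ be the derivatives with respect to $k_y$ of $\log Z(h+k,0)$, $\log Z(h,k)$ and $\log Z(0,k)$ respectively. Then
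\[
0<b \leq a \qquad \text{and} \qquad a+(q-1)b \leq qc .
\]
\end{corollary}

\begin{proof}
We have $a=\EE_{h+k,0}R_y$ and $b=\EE_{k,h}R_y$, so the first claim follows from \eqref{means}. By \eqref{symmetry},
\[
a+(q-1)b=1+(q-1)\big(\EE_{h,k}Y_y-\EE_{h+k,0}Y_y\big).
\]
By \eqref{covs} with $f=-Y_y$, this is nonincreasing in each $h_x$. At $h=0$ we have $a=b=c$.
\end{proof}

\subsection{Unwiring}

\begin{proof}[Proof of Theorem~\ref{thm:unwire}]
By continuity we may assume that all weights and fields are finite. Let $V$ consist of the vertices of $G$ other than $o$, and let $k_x=J_{ox}$. Then $\omega$ has law $\phi_G$ under $\PP_{0,k}$. Define
\[
F=\EE_{0,k}\big[e^{-\gamma h(C_o \cap V)}\big], \qquad \rho=\frac{Z(h,k)}{Z(h+k,0)} \leq 1 .
\]
Sorting configurations by whether $o \con \gh$, and writing $\tilde\rho=e^{-h_o}\rho$, we get
\[
\phi_G^h(o \ncon \gh)=\frac{qZ(h,k)}{qZ(h,k)+e^{h_o}Z(h+k,0)-Z(h,k)}=\frac{q\tilde\rho}{1+(q-1)\tilde\rho} \geq \tilde\rho .
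\]
So \eqref{unwire field} will follow from $F \leq \rho^\gamma$. We prove this by induction on $|V|$, and then on the number of nonzero coordinates of $k$. If $k=0$, both sides are $1$.

Otherwise pick $y$ with $k_y>0$, and let $k_y$ vary over $[0,\infty)$. The inequality holds at $k_y=0$ by induction. As $k_y \to \infty$ the vertex $y$ merges with $o$, and $F$ and $\rho$ tend to
\[
F_\infty=e^{-\gamma h_y}\widehat F, \qquad \rho_\infty=e^{-h_y}\widehat\rho,
\]
where the hats refer to the model on $V \setminus \{y\}$ with fields $h_x$ and $k_x+J_{yx}$. Thus $F_\infty \leq \rho_\infty^\gamma$, again by induction.

Each of $Z(h+k,0)$, $Z(h,k)$, $Z(0,k)$ and $Z(0,k)F$ is an affine function of $e^{k_y}$. With $a,b,c$ as in Corollary~\ref{cor:abc}, and primes denoting derivatives in $k_y$, this gives
\[
F'=c\,(F_\infty-F), \qquad (\rho^\gamma)'=-\gamma(a-b)\rho^\gamma, \qquad \rho_\infty=\rho\, b/a .
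\]
Put $z=b/a \in (0,1]$. Concavity gives $\gamma\tanh s \leq \tanh \gamma s$ for $s \geq 0$. With $z=e^{-2s}$, this reads $\gamma(1-z)(1+z^\gamma) \leq (1+z)(1-z^\gamma)$, or equivalently
\[
\gamma(1-z) \leq \Big(\frac{1+\gamma}{2}+\frac{1-\gamma}{2}\,z\Big)(1-z^\gamma)=\frac{1+(q-1)z}{q}\,(1-z^\gamma).
\]
Multiplying by $a$ and using Corollary~\ref{cor:abc}, we obtain $\gamma(a-b) \leq c(1-z^\gamma)$. In other words, $(\rho^\gamma)' \geq c\,(\rho_\infty^\gamma-\rho^\gamma)$. Therefore
\[
(\rho^\gamma-F)' \geq -c\,(\rho^\gamma-F),
\]
which says that $Z(0,k)(\rho^\gamma-F)$ is nondecreasing in $k_y$. It is nonnegative at $k_y=0$, and \eqref{unwire field} follows. For the remaining claims, take $h=\infty$ on $T$ and $h=0$ elsewhere, and use $(1-x)^\gamma \leq 1-\gamma x$.
\end{proof}

\section{Large clusters in the $p \uparrow p_c$ limit}
\label{sec:large}

For the rest of the proof we assume, aiming at a contradiction, that $\theta^1(p_c,q)>0$. Let $w_c=p_c/(1-p_c)$. For $\varepsilon \geq 0$, let $\phi_\varepsilon$ and $\phi_{\Lambda,\varepsilon}$ be the free measures on $\Z^d$ and on a box $\Lambda$ with all weights equal to $w_ce^{-\varepsilon}$. Applying \eqref{unwire set} to $\Lambda_r$ and its boundary, and letting $r \to \infty$, we see that
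\[
\theta:=\phi_0(0 \con \infty) \geq \gamma\,\theta^1(p_c,q)>0.
\]
On the other hand, $\phi_\varepsilon$ has no infinite cluster when $\varepsilon>0$.

Given $m \geq 1$ and $r>m$, let $\psi_{r,\varepsilon}$ be $\phi_{\Lambda_r,\varepsilon}$ with a \emph{seed} at the origin, meaning that all edges of $\Lambda_m$ are forced open. The aim of this section is to find two well separated scales. At the smaller one the cluster of the seed is already large, and at the larger one it still reaches the boundary.

\begin{proposition}
\label{prop:scales}
For every $\eta \in (0,1/2)$ there is an $m$ with the following property. For every integer $A \geq 2$ and every $K_0 \geq 1$, there are $\varepsilon \in (0,1)$ and $n>m$ such that
\begin{enumerate}
\item $\psi_{n,\varepsilon}(|C_0| \geq K_0/\varepsilon) \geq 1/2$, and
\item $\psi_{An,\varepsilon}(0 \con F) \geq 1-\eta$ for every orthant face $F$ of $\Lambda_{An}$.
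\end{enumerate}
\end{proposition}

To prove this we need the following lemma. It refines the classical use of convexity of the pressure; compare \cite[Chapter 4]{grimmett}.

\begin{lemma}
\label{lem:volume}
For every $\eta_0>0$ there is an $m$ such that, for every $K \geq 1$ and all sufficiently small $\varepsilon>0$,
\[
\psi_{r,\varepsilon}\big(0 \ncon \partial\Lambda_r,\ |C_0|<K/\varepsilon\big) \leq \eta_0 \qquad \text{for all } r>m .
\]
\end{lemma}

\begin{proof}
Fix $\alpha>0$ with $e\,(3\alpha)^\gamma \leq \eta_0$. By ergodicity we can choose $m$ with $\phi_0(\Lambda_m \ncon \infty) \leq \alpha$. Let $\mathcal A_x$ be the event that $x$ is joined to $\partial\Lambda_M(x)$ by open lattice edges, where $M$ is so large that $|\Lambda_m|\,(\phi_0(\mathcal A_0)-\theta) \leq \alpha$. Given $K$, put
\[
s=\min\{1/|\Lambda_M|,\ t/K\}, \qquad h=s\varepsilon/t .
\]
Let $\Lambda$ be a large cube with edge set $E$, and let $\mu$ be the measure $\phi_{\Lambda,\varepsilon}$ with the constant field $h$ added. Write $|\omega|$ for the number of open lattice edges, and $\pi_\varepsilon$ for the $\phi_\varepsilon$-probability that a given edge is open. Error terms refer to the limit $\Lambda \uparrow \Z^d$ with $\varepsilon$ fixed.

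Sample $\omega$ from $\phi_{\Lambda,0}$, colour each cluster red with probability $1/q$, and set
\[
X=-\varepsilon|\omega|+h\sum_{x \in \Lambda}(R_x-1/q).
\]
Tilting this law by $e^X$ gives the joint law of lattice edges and colours under $\mu$. By convexity, $\log\EE e^X$ is at most the tilted mean of $X$. As $\mu[R_x]-1/q=t\,\mu(x \con \gh)$, this says that
\begin{equation}
\label{upper}
\log\EE e^X \leq \varepsilon\Big(-\mu\big[|\omega|\big]+s\sum_{x}\mu(x \con \gh)\Big).
\end{equation}
For a lower bound, let $W$ be the set of vertices joined to $\partial\Lambda$. Require $W$ to be red, and apply Jensen's inequality to the colours of the other clusters. This gives $\EE[e^X \mid \omega] \geq q^{-|\partial\Lambda|}e^{\varepsilon(-|\omega|+s|W|)}$. The restriction of $\phi_0$ to $\Lambda$ has density at most $q^{|\partial\Lambda|}$ with respect to $\phi_{\Lambda,0}$, and $\phi_0(x \in W) \geq \theta$. A second use of Jensen's inequality yields
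\begin{equation}
\label{lower}
\log\EE e^X \geq \varepsilon\big(-\pi_0|E|+s\theta|\Lambda|\big)-o(|\Lambda|).
\end{equation}

Now consider $-|\omega|+s\sum_x\one(\mathcal A_x)$, the sum being over those $x$ with $\Lambda_M(x) \subseteq \Lambda$. An edge affects at most $|\Lambda_M| \leq 1/s$ of these events, so this function is decreasing. Since $\mu$ dominates $\phi_{\Lambda,\varepsilon}$,
\[
-\mu\big[|\omega|\big]+s\sum_x\mu(\mathcal A_x) \leq -\pi_\varepsilon|E|+s\,\phi_0(\mathcal A_0)|\Lambda|+o(|\Lambda|).
\]
If $x \con \gh$ and $\mathcal A_x$ fails, then a ghost edge at $\Lambda_M(x)$ is open, which has probability at most $h|\Lambda_M|$. Combining these facts with \eqref{upper} and \eqref{lower}, we get
\[
\frac{1}{|\Lambda|}\sum_x\mu(\mathcal A_x,\ x \ncon \gh) \leq \frac{d(\pi_0-\pi_\varepsilon)}{s}+\phi_0(\mathcal A_0)-\theta+h|\Lambda_M|+o(1).
\]
If $\Lambda_m(y) \ncon \gh$, then either $\mathcal A_x$ fails for all $x \in \Lambda_m(y)$, or some such $x$ satisfies $\mathcal A_x$ and $x \ncon \gh$. The average of $\mu(\Lambda_m(y) \ncon \gh)$ over $y$ is therefore at most
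\[
\phi_\varepsilon\Big(\bigcap_{x \in \Lambda_m}\mathcal A_x^c\Big)+\alpha+|\Lambda_m|\Big(\frac{d(\pi_0-\pi_\varepsilon)}{s}+h|\Lambda_M|\Big)+o(1).
\]
By left-continuity, this is at most $3\alpha+o(1)$ once $\varepsilon$ is small enough.

Fix such an $\varepsilon$ and any $r>m$. Let $\bar h$ be the field on $\Lambda_r$ equal to $\infty$ on $\partial\Lambda_r$ and to $h$ elsewhere. Whenever $\Lambda_r(y) \subseteq \Lambda$, comparison of boundary conditions gives $\psi^{\bar h}_{r,\varepsilon}(0 \ncon \gh) \leq \mu(\Lambda_m(y) \ncon \gh)$. Hence $\psi^{\bar h}_{r,\varepsilon}(0 \ncon \gh) \leq 3\alpha$, and Theorem~\ref{thm:unwire} removes the field:
\[
\psi_{r,\varepsilon}\big[e^{-\gamma h|C_0|}\,\one(0 \ncon \partial\Lambda_r)\big] \leq (3\alpha)^\gamma .
\]
Finally, $\gamma h|C_0| \leq 1$ when $|C_0|<K/\varepsilon$, and the lemma follows from the choice of $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scales}]
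Take $m$ from Lemma~\ref{lem:volume} with $2\eta_0=\eta^{d2^d}$. Let $\beta=(2A)^d$ and $K=\beta K_0$, and define
\[
\nu(\varepsilon,v)=\min\{r>m \mid \psi_{r,\varepsilon}(|C_0| \geq v) \geq 1/2\}, \qquad \bar\nu(\varepsilon)=\nu(\varepsilon,K/\varepsilon).
\]
The function $\nu$ is nondecreasing in both arguments. For $\varepsilon>0$ we have $\psi_{r,\varepsilon}(0 \con \partial\Lambda_r) \to 0$ as $r \to \infty$, because $\phi_\varepsilon$ has no infinite cluster. So the lemma shows that $\bar\nu(\varepsilon)$ is finite for small $\varepsilon$.

We claim that $\bar\nu(\varepsilon)>A\,\nu(\varepsilon,K_0/\varepsilon)$ for arbitrarily small values of $\varepsilon$. If not, then for all small $\varepsilon$,
\[
\bar\nu(\varepsilon) \leq A\,\nu(\varepsilon,K_0/\varepsilon) \leq A\,\nu(\beta\varepsilon,K_0/\varepsilon)=A\,\bar\nu(\beta\varepsilon).
\]
This gives $\bar\nu(\beta^{-j})=O(A^j)$ as $j \to \infty$. But a cube of radius $\bar\nu(\beta^{-j})$ must contain at least $K\beta^j=K(2A)^{dj}$ vertices, a contradiction.

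Choose a small $\varepsilon$ as in the claim and put $n=\nu(\varepsilon,K_0/\varepsilon)$, so that (1) holds. Since $An<\bar\nu(\varepsilon)$, we have $\psi_{An,\varepsilon}(|C_0|<K/\varepsilon)>1/2$. The lemma and FKG then give $\psi_{An,\varepsilon}(0 \ncon \partial\Lambda_{An}) \leq 2\eta_0$. By FKG and symmetry, this probability is at least $\psi_{An,\varepsilon}(0 \ncon F)^{d2^d}$, which proves (2).
\end{proof}

\section{Seeds and the transport of connections}
\label{sec:seeds}

Steering a cluster by means of seeds and orthant faces, at the price of a small increase in $p$, is the method of Grimmett and Marstrand~\cite{gm}. Its combination with the gluing inequality is due to Kozma and Nitzan~\cite{kn}. In our version, the increase is only a fraction of the distance to $p_c$.

An \emph{$L$-chain} is a sequence of cubes $Q_0,\dots,Q_j$ of radius at least $4L$ such that $Q_i \subseteq Q_{i+1}^{+L}$ and $Q_{i+1} \subseteq Q_i^{+L}$ for all $i<j$. Its \emph{support} is the union of the graphs $Q_i^{+3L}$.

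\begin{proposition}
\label{prop:transport}
For every $\delta \in (0,1)$ and $N \geq 1$, there are $\varepsilon>0$ and an integer $L \geq 1$ for which the following holds. Let $Q_0,\dots,Q_j$ be an $L$-chain with $j \leq N$. Let $G$ be a finite weighted subgraph of $\Z^d$ containing its support, on which all weights lie in $[w_ce^{-\varepsilon},\infty]$, and let $o$ be a vertex outside the support. If $G'$ is obtained by multiplying the weights on the support by $e^{\varepsilon/3}$, then
\[
\phi_{G'}(o \con Q_j) \geq \phi_G(o \con Q_0)-\delta .
\]
\end{proposition}

We first fix the constants. Let $\eta=\delta/(2dN)$, and take $m$ from Proposition~\ref{prop:scales}. There is a constant $c_0=c_0(m) \in (0,1)$ such that, in any graph, a cube of radius $m$ with weights at least $w_c/e$ has all its edges open with probability at least $c_0$. Put
\[
c_1=\gamma\,(c_0/8)^2, \qquad I=\lceil 1/(c_1\eta)\rceil, \qquad A=8dI, \qquad K_0=6dN|\Lambda_m|/c_0 .
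\]
Now take $\varepsilon$ and $n$ from Proposition~\ref{prop:scales}, and put
\[
L=An/2, \qquad D=2(n+1)I, \qquad \sigma=\varepsilon/K_0 .
\]
Then $dD \leq L$ and $\sigma \leq 1/2$.

In the next three lemmas, $B$ is a box, $G$ is a finite weighted subgraph of $\Z^d$ containing $B^{+(D+2L)}$ with weights at least $w_ce^{-\varepsilon}$ there, and $o \notin B^{+D}$. We \emph{mark} each vertex of $B^{+D}$ with probability $\sigma$, independently of everything else. Let $\zeta$ be the set of marks, and let $\PP$ be the joint law of $\zeta$ and $\omega \sim \phi_G$.

\begin{lemma}
\label{lem:catch}
We have $\PP(o \con B,\ o \ncon \zeta) \leq \eta$.
\end{lemma}

\begin{proof}
For $0 \leq i \leq I$, let $G_i$ be the subgraph of $G$ induced by the vertices at distance at least $2i(n+1)$ from $B$. Let $\mathcal F_i$ be generated by the edges and marks in $G_i$. Let $\mathcal X_i \in \mathcal F_i$ be the event that $o$ is joined to a mark within $G_i$. Thus $\mathcal X_I \subseteq \dots \subseteq \mathcal X_0=\{o \con \zeta\}$. We claim that for $1 \leq i \leq I$,
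\begin{equation}
\label{one shell}
\PP(\mathcal X_{i-1} \mid \mathcal F_i) \geq c_1\,\PP(o \con B \mid \mathcal F_i).
\end{equation}

Condition on $\mathcal F_i$. Let $\varphi$ be the random cluster measure on $G_{i-1}$ in which the edges of $G_i$ are forced into their revealed states, and put
\[
T=\{x \mid \dist(x,B)=(2i-2)(n+1)\}, \qquad S=\{x \mid \dist(x,B)=(2i-1)(n+1)\}.
\]
The conditional law of $\omega$ on $G_{i-1}$ lies between $\varphi$ and $\varphi^T$. A path from $o$ to $B$ reaches $S$ and then $T$ before it leaves $G_{i-1}$. So by \eqref{unwire set},
\begin{equation}
\label{reach middle}
\varphi(o \con S) \geq \varphi(o \con T) \geq \gamma\,\varphi^T(o \con T) \geq \gamma\,\PP(o \con B \mid \mathcal F_i).
\end{equation}

For $a \in S$, the cube $\Lambda_n(a)$ lies in $G_{i-1}$ and is disjoint from $G_i$. Call $a$ \emph{useful} if
\[
\phi_{\Lambda_n(a),\varepsilon}\big(a \con \zeta \cap \Lambda_n(a)\big) \geq c_0/8 .
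\]
This depends only on marks that are independent of $\mathcal F_i$. By Proposition~\ref{prop:scales}(1), we have $\phi_{\Lambda_n,\varepsilon}(|C_0| \geq 1/\sigma) \geq c_0/2$, and a set of at least $1/\sigma$ vertices contains a mark with probability at least $1/2$. The left side of the last display therefore has mean at least $c_0/4$, and $a$ is useful with probability at least $c_0/8$.

Let $S(\zeta)$ be the set of useful vertices, and let $\EE_\zeta$ denote the average over the unrevealed marks. For each configuration with $o \con S$, fix a vertex of $S$ joined to $o$. It is useful with probability at least $c_0/8$, so $\EE_\zeta\,\varphi(o \con S(\zeta)) \geq (c_0/8)\,\varphi(o \con S)$. For fixed $\zeta$, every useful $a$ has $\varphi(a \con \zeta) \geq c_0/8$, where only marks in $G_{i-1}$ are counted. Theorem~\ref{thm:glue} now gives
\[
\PP(\mathcal X_{i-1} \mid \mathcal F_i) \geq \EE_\zeta\,\varphi(o \con \zeta) \geq (c_0/8)^2\,\varphi(o \con S).
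\]
Together with \eqref{reach middle}, this proves \eqref{one shell}.

Integrating \eqref{one shell} over the complement of $\mathcal X_i$, we get $\PP(\mathcal X_{i-1} \setminus \mathcal X_i) \geq c_1\PP(o \con B,\ o \ncon \zeta)$. The $I$ events on the left are disjoint, and $c_1I \geq 1/\eta$.
\end{proof}

We now plant a seed at every mark. Let $G_\zeta$ be $G$ with the edges of $\Lambda_m(x)$ forced open for all $x \in \zeta$. Let $G^+$ be $G$ with the weights in $B^{+(D+2L)}$ multiplied by $e^{\varepsilon/(3dN)}$.

\begin{lemma}
\label{lem:plant}
The average of $\phi_{G_\zeta}$ over $\zeta$ is stochastically dominated by $\phi_{G^+}$.
\end{lemma}

\begin{proof}
Fix $x \in B^{+D}$, and let $\varphi$ be a random cluster measure whose weights are at least those of $G$. Let $\mathcal O$ be the event that all edges of $\Lambda_m(x)$ are open, and let $\xi$ be the number of open edges in $\Lambda_m(x)$. The measure $(1-\sigma)\varphi+\sigma\varphi(\,\cdot \mid \mathcal O)$ is proportional to $(1+\alpha\one_{\mathcal O})\varphi$, where
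\[
\alpha=\frac{\sigma}{(1-\sigma)\varphi(\mathcal O)} \leq \frac{2\sigma}{c_0}.
\]
It satisfies the FKG lattice condition, and $(1+\alpha)^\xi/(1+\alpha\one_{\mathcal O})$ is increasing. Hence it is dominated by the measure obtained from $\varphi$ by multiplying the weights in $\Lambda_m(x)$ by $1+2\sigma/c_0$.

Apply this to the vertices $x$ one at a time, keeping the remaining marks fixed. Each edge lies in at most $|\Lambda_m|$ of the cubes. Its weight is thus multiplied in total by at most $\exp(2\sigma|\Lambda_m|/c_0)=e^{\varepsilon/(3dN)}$.
\end{proof}

\begin{lemma}
\label{lem:step}
Let $T$ be a set of vertices such that, for every $x \in B^{+D} \setminus T$, some orthant face of $\Lambda_{2L}(x)$ lies in $T$. Then $\phi_{G^+}(o \con T) \geq \phi_G(o \con B)-2\eta$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:scales}(2), we have $\phi_{G_\zeta}(x \con T) \geq 1-\eta$ for every $\zeta$ and every $x \in \zeta$. Theorem~\ref{thm:glue} gives
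\[
\phi_{G_\zeta}(o \con T) \geq (1-\eta)\,\phi_{G_\zeta}(o \con \zeta) \geq \phi_G(o \con \zeta)-\eta .
\]
Average over $\zeta$, and use Lemmas~\ref{lem:catch} and~\ref{lem:plant}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
We pass from a cube $Q=\prod_i P_i$ of the chain to the next cube $Q'=\prod_i P_i'$ one coordinate at a time. For $0 \leq l \leq d$, let
\[
B_l=\prod_{i \leq l}(P_i')^{-(d-l)D} \times \prod_{i>l}P_i^{+lD}.
\]
Then $B_0=Q$ and $B_d=Q'$. Since $dD \leq L$, all sides of these boxes have length at least $6L$, and $B_{l-1}^{+(D+2L)} \subseteq Q^{+3L}$ for $1 \leq l \leq d$.

The boxes $B_{l-1}^{+D}$ and $B_l$ differ only in their $l$-th sides, and the $l$-th side of the former lies within distance $L+dD \leq 2L$ of that of the latter. So if $x \in B_{l-1}^{+D} \setminus B_l$, then one of $x_l \pm 2L$ lies in the $l$-th side of $B_l$. For each $i \neq l$, one of $[x_i-2L,x_i]$ and $[x_i,x_i+2L]$ lies in the $i$-th side of $B_l$. Thus $B_l$ contains an orthant face of $\Lambda_{2L}(x)$, and Lemma~\ref{lem:step} applies with $B=B_{l-1}$ and $T=B_l$.

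The whole chain needs at most $dN$ applications of the lemma. The probability drops by at most $2\eta dN=\delta$. Only weights on the support change, each by a factor of at most $e^{\varepsilon/3}$.
\end{proof}

\section{An infinite cluster below the critical point}
\label{sec:renorm}

The losses in Proposition~\ref{prop:transport} add up along a long chain. We stop them from accumulating by the device of Kozma and Nitzan~\cite{kn}: reveal a corridor slice by slice, and halt as soon as the next slice is very likely to be crossed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta>0$ so small that oriented site percolation on $\Z_{\geq 0}^2$ with density $1-6\delta$ has an infinite path from the origin with positive probability. Choose $S$ with $(1-\delta)^S \leq \delta$. Take $\varepsilon$ and $L$ from Proposition~\ref{prop:transport} with $N=40(S+4)+3$, and put
\[
w_0=w_ce^{-\varepsilon}, \qquad w_1=w_ce^{-2\varepsilon/3}, \qquad w_2=w_ce^{-\varepsilon/3}.
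\]
We will show that $\phi_{\varepsilon/3}$, whose weights are $w_2<w_c$, has an infinite cluster.

\emph{Geometry.} Let $M=20L(S+4)$. A site $u \in \Z^2$ has \emph{centre} $c_u=(Mu_1,Mu_2,0,\dots,0)$ and \emph{hub} $\Lambda_{20L}(c_u)$. For $i \in \{1,2\}$, define the tube
\[
T_{u,i}(a,b;r)=\{c_u+x \mid a \leq x_i \leq b,\ |x_l| \leq r \text{ for all } l \neq i\},
\]
and call $x_i$ the \emph{height}. The \emph{arm} $(u,i)$ consists of the edges of $T_{u,i}(20L,20L(S+2);7L)$ that are not edges of the hub. Let $F_j$ be the cross-section of this tube at height $20Lj$. For $1 \leq j \leq S$, \emph{slice} $j$ consists of the edges of the arm whose higher endpoint has height in $(20Lj,20L(j+1)]$.

Let $o$ be the centre of the site $(-1,0)$. We will reveal the states of edges gradually, starting by declaring open the straight segment from $o$ to the cross-section $F_2$ of the arm $((-1,0),1)$. In every finite-volume measure below, the graph consists of the edges revealed to be open, with weight $\infty$, together with the unrevealed edges that we specify.

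We say that an arm is \emph{ready at $j$} if none of its edges above height $20Lj$ has been revealed closed, and if $o \con F_{j+1}$ has probability at least $1-\delta$ when its unrevealed edges are given weight $w_1$. By monotonicity, a ready arm stays ready when edges outside it are revealed. Initially the arm $((-1,0),1)$ is ready at $1$.

\emph{The exploration.} Go through the sites $z \in \Z_{\geq 0}^2$ in increasing order of $z_1+z_2$. We examine $z$ if it is the origin, or if $z-e_1$ or $z-e_2$ has been declared good. In either case there is a ready arm $(u,l)$ with $z=u+e_l$. Fix one, and suppose that it is ready at $j$. Let $P$ be the set of unrevealed edges in $T_{u,l}(20Lj,M;10L)$ and in the hub of $z$. It contains all unrevealed edges of the ready arm.

Let $\mu$ be the measure with weight $w_2$ on $P$ and weight $w_1$ on both arms of $z$. Let $\mu_i$ be the same measure with only the arm $(z,i)$ present. We then do the following.
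\begin{enumerate}
\item Reveal $P$ according to its marginal under $\mu$.
\item Treat the two arms $(z,i)$ separately. Reveal the slices $1,2,\dots,S$ of the arm in turn, according to $\mu_i$ conditioned on $P$ and on the earlier slices of this arm. Just before revealing slice $k$, stop if the conditional probability of $o \con F_{k+1}$ is at least $1-\delta$. The arm is then ready at $k$.
\end{enumerate}
Declare $z$ \emph{good} if we stop in both arms.

Outside the hubs, the tubes belonging to different edges of $\Z^2$ are disjoint, and an arm ends before the next hub. Consequently, when $z$ is examined, no revealed edge meets its hub or its arms, and no edge of $T_{u,l}(20Lj,M;10L)$ above height $20Lj$ has been revealed closed. Moreover, once we have stopped in the arm $(z,i)$, its remaining edges stay unrevealed until $z+e_i$ is examined.

\emph{The probability of being good.} Condition on everything that happened before $z$ was examined, and fix $i$. Let $Q_0$ be the cube of radius $7L$ with the same centre as the cross-section $F_{j+1}$ of the ready arm $(u,l)$. Shrink it to radius $4L$ in three steps. Then move it in steps of length $L$, first to $c_z$ and then along the arm $(z,i)$ to height $20L(S+1)+10L$. This is an $L$-chain with at most $N$ steps. Its support avoids $o$, and consists of edges of $P$, edges of the arm $(z,i)$, and edges revealed to be open.

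Give $P$ the weight $w_1$ and the arm $(z,i)$ the weight $w_0$. By readiness, $o \con Q_0$ then has probability at least $1-\delta$. By Proposition~\ref{prop:transport} and monotonicity, $o$ is joined to the last cube of the chain with $\mu_i$-probability at least $1-2\delta$.

Let $\mathcal E_k$ be the event that $o$ is joined to the cross-section $F_{k+1}$ of the arm $(z,i)$, in the graph of $\mu_i$. This arm can be entered only through $F_1$. Hence $\mathcal E_1 \supseteq \dots \supseteq \mathcal E_S$, the event $\mathcal E_k$ is determined by $P$ and the first $k$ slices, and $\mu_i(\mathcal E_S) \geq 1-2\delta$.

For the purpose of the estimate, imagine that all $S$ slices are sampled even if we stop. The marginal of $\mu$ on $P$ dominates that of $\mu_i$, and the conditional $\mu_i$-probability of $\mathcal E_S$ is increasing in the configuration on $P$. So $\mathcal E_S$ has probability at least $1-2\delta$ in our sampling as well. On the other hand, the probability that we never stop and that $\mathcal E_1,\dots,\mathcal E_S$ all occur is at most $(1-\delta)^S \leq \delta$. Thus we fail to stop in a given arm with probability at most $3\delta$, and $z$ is good with conditional probability at least $1-6\delta$.

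By comparison with oriented site percolation, infinitely many sites are good with positive probability. If $z$ is good, then $o$ is joined to the hub of $z$ by revealed open edges, since otherwise no arm of $z$ could be ready. So the revealed cluster of $o$ is infinite with positive probability.

\emph{Domination.} It remains to compare the revealed configuration with a sample $\omega$ of $\phi_{\varepsilon/3}$, conditioned on the initial segment being open. Carry out the exploration one edge at a time, and reveal the same edge of $\omega$ using the same uniform random variable. Suppose that all edges revealed open so far are open in $\omega$. The probability that we open the next edge is computed from a finite random cluster measure in which each previously revealed edge has weight $0$ unless it was revealed open, and each other edge has weight at most $w_2$. By monotonicity, this is at most the conditional probability that the edge is open in $\omega$. So, by induction, every edge revealed open is open in $\omega$.

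The initial segment is open with positive probability, and hence $\phi_{\varepsilon/3}(o \con \infty)>0$. This is impossible since $w_2<w_c$. The assumption $\theta^1(p_c,q)>0$ was therefore false.
\end{proof}

The hypothesis $q<2$ entered only through Theorem~\ref{thm:unwire}. The proof gives no rate of decay, because Lemma~\ref{lem:volume} rests on a limiting argument. This leaves a natural question.

\begin{problem}
For $d \geq 3$ and $1<q<2$, does $\phi^1_{p_c,q}(0 \con \partial\Lambda_n)$ decay at least as fast as a negative power of $n$?
\end{problem}

\end{document}
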